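# The theta correspondence for real dual pairs of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the theta correspondence for every real reductive dual pair of type I and every irreducible admissible representation, with no restriction on the sizes of the two groups. In the range where matrix coefficients can be integrated, the full theta lift is shown to be exact and to send irreducible representations to irreducible ones or to zero. As an application we prove the conjecture of Gan, Qiu and Takeda on doubling zeta integrals at real places. Their local–global criterion for the nonvanishing of theta lifts therefore holds over every number field.

## 1. Introduction

Howe duality says that the local theta correspondence is a bijection. It is due to Howe [H] over $\mathbb R$, and to Waldspurger, Gan–Takeda [GT] and Gan–Sun over $p$-adic fields. The underlying problem is to say which representations occur and what the bijection is.

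For $p$-adic symplectic–orthogonal and unitary pairs this was solved by Atobe–Gan [AG] and Bakić–Hanzer [BH]. It is also solved for complex pairs and archimedean pairs of type II [AB1, M, LPTZ]. For real pairs of type I it has remained open (see the introduction of [I]). The best general results known to me cover:

- pairs with a compact member [KaV];
- pairs of equal or almost equal size [M, AB2, P, LPTZ];
- sufficiently regular discrete series [L2];
- tempered representations of unitary groups. Here Atobe [A] determined the nonvanishing, and Ichino [I] identified the lifts by a global argument conditional on Arthur's multiplicity formula.

The full theta lift of a unitary representation is known to be irreducible in the stable range, apart from one exception [LM]. We treat the general case, by local methods.

### Notation

Let $\mathbb D=\mathbb R,\mathbb C$ or $\mathbb H$, and put $d=1,1,2$ respectively. Let $W,V$ be spaces over $\mathbb D$, one Hermitian and one skew-Hermitian, with isometry groups $G,H$. Define $\alpha$ by the table.

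| $G$ | $H$ | $\alpha$ |
|---|---|---|
| $Sp(2n,\mathbb R)$ | $O(r,s)$ | $r+s-2n-1$ |
| $O(p,q)$ | $Sp(2n,\mathbb R)$ | $2n+1-p-q$ |
| $U(p,q)$ | $U(r,s)$ | $r+s-p-q$ |
| $Sp(p,q)$ | $O^*(2n)$ | $2n-1-2(p+q)$ |
| $O^*(2n)$ | $Sp(r,s)$ | $2(r+s)+1-2n$ |

Exchanging $G$ and $H$ changes the sign of $\alpha$. So it suffices to describe the correspondence for $\alpha\ge0$. Put
$$c=\frac{\alpha+d}2,\qquad b=\max\Big(0,\frac{\alpha-d}2\Big).$$

Representations of $G$ and $H$ are Casselman–Wallach representations, and $\omega$ is the smooth Weil representation. Let $\Theta(M)$ be the space of Hausdorff $G$-coinvariants of $\omega\,\widehat\otimes\, M$. For irreducible $\pi$, let $\theta(\pi)$ be the irreducible quotient of $\Theta(\pi)$, or $0$. In the convention of [GT], this is the lift of $\pi^\vee$. We write $\bar\Theta$ for the same functor built from $\bar\omega$.

Every irreducible $\pi$ is the Langlands quotient of a standard module
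$$m\rtimes\tau,\qquad m=\delta_1\times\dots\times\delta_r .$$
Here the $\delta_i$ are essentially discrete series of groups $GL_{k_i}(\mathbb D)$, with exponents $s_1\ge\dots\ge s_r\ge0$. The representation $\tau$ is *basic*, which essentially means a limit of discrete series. Put $e(\pi)=s_1$, or $0$ if $r=0$. Let $\mathcal C$ be the category of representations whose composition factors satisfy $e(\pi)<c$. It contains all tempered representations.

To a basic $\tau$ we attach in §2.2 an explicit representation $A(\tau)$ of $H$. When $G$ is not orthogonal, it is a module $A_{\mathfrak q}(\lambda)$ with Levi factor $U(1)^\ell\times H_0$, or zero. An induced representation $m\rtimes(\cdot)$ of $H$ is understood to be zero if $H$ lacks the required parabolic subgroup.

### Results

**Theorem A.** *Assume $\alpha\ge0$.*

1. *For every standard module, $\Theta(m\rtimes\tau)\cong m\rtimes A(\tau)$.*
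2. *The functor $\Theta$ is exact on $\mathcal C$. For $M\in\mathcal C$, integration of matrix coefficients gives a perfect pairing between $\Theta(M)$ and $\bar\Theta(M^\vee)$. For irreducible $\pi\in\mathcal C$, the lift $\Theta(\pi)$ is irreducible or zero. In particular, for such $\pi$,*
$$[\pi]=\sum_i n_i\,[m_i\rtimes\tau_i]\quad\Longrightarrow\quad[\theta(\pi)]=\sum_i n_i\,[m_i\rtimes A(\tau_i)].$$
3. *Let $\pi$ be any irreducible representation. Write it as the Langlands quotient $L(m;\pi_1)$ of $m\rtimes\pi_1$, where $m$ collects the $\delta_i$ with $s_i>b$. Then $\pi_1\in\mathcal C$. The lift $\theta(\pi)$ is nonzero if and only if $m\rtimes\theta(\pi_1)$ is nonzero. In that case $e(\theta(\pi_1))\le b$ and*
$$\theta(\pi)=L\big(m;\theta(\pi_1)\big).$$

This determines the correspondence, and hence all first occurrence indices. In part 2 the answer is a character formula. The Langlands parameter is extracted from it by a finite procedure, as follows.

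**Corollary B.** *List the irreducibles $\pi_1,\pi_2,\dots$ of $\mathcal C$ with a given infinitesimal character in order of nondecreasing $\sum k_js_j^2$. Let $m_i\rtimes\tau_i$ be their standard modules, and put $B_i=m_i\rtimes A(\tau_i)$. Then $\theta(\pi_i)$ is the unique composition factor of $B_i$ that occurs in no earlier $B_j$, and is zero if there is none.*

*Equivalently, expand the $[B_i]$ in the standard modules of $H$, ordered in the same way, and row-reduce with respect to last nonzero entries. If row $i$ becomes zero, then $\theta(\pi_i)=0$. Otherwise its pivot is the Langlands parameter of $\theta(\pi_i)$.*

For $\mathbb D\neq\mathbb H$, let $\mathcal Z(s)$ be the doubling zeta integral of $\pi$, and put $\mathcal Z^*(s)=\mathcal Z(s)/L(s+\frac12,\pi)$. The $L$-factor carries the usual twist by the character attached to $V$.

**Theorem C.** *Let $\mathbb D\ne\mathbb H$ and $\alpha\ge0$, and let $\pi$ be irreducible. Then $\theta(\pi)\neq0$ if and only if $\mathcal Z^*(\alpha/2)$ is nonzero on the Siegel–Weil sections attached to $V$.*

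This is the real case of [GQT, Conjecture 11.5]. It was known for orthogonal $G$ and for $\alpha\le1$ [GQT, Y], and for limits of discrete series of unitary groups [I]. Gan, Qiu and Takeda showed that it is the only missing ingredient in the following criterion (see the end of their introduction).

**Corollary D.** *Let $(W,V)$ be a symplectic–orthogonal or unitary pair over any number field, in the range of [GQT]: $0<2\alpha\le\dim V$, and $V$ has Witt index at most $\dim W$. Let $\pi$ be a cuspidal representation whose global lifts to the smaller spaces in the Witt tower of $V$ vanish. Then its global lift to $V$ is nonzero if and only if all its local lifts are nonzero and $L(\frac{\alpha+1}2,\pi)\ne0$.*

The main new tool is Theorem 3.1: $\Theta$ commutes with all the translation functors obtained from the standard representation, with one exception. These functors play the role that Jacquet functors play in [GT]. Section 4 adapts Kudla's filtration [K]. The pairing by matrix coefficients is due to Li [L1].

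## 2. Conventions and standard facts

### 2.1. The Weil representation

Put $n_W=d\dim W$. Put $\eta_W=1,-1,0$ according as the complexification of $G$ is orthogonal, symplectic or general linear, and likewise for $V$. Then $\eta_V=-\eta_W$ and $\alpha=n_V-n_W-\eta_V$.

When the other space has odd dimension, we replace $Sp(2n,\mathbb R)$ by its metaplectic cover and $U(p,q)$ by its $\det^{1/2}$-cover, and use genuine representations. The Lie algebras act on $\omega$ through the ambient symplectic Lie algebra. The maximal compact subgroup of an orthogonal group fixes the Gaussian. Other normalizations differ by character twists. Tensor products of Fréchet spaces are completed.

On $GL_k(\mathbb D)$ put $\nu=|\det_{\mathbb R}|^{1/d}$. The exponent of $\delta$ is the real number $s$ such that $\delta\nu^{-s}$ is unitary. Induction is normalized. We include in $\rtimes$ the twist by $\chi^{-1}$ for $G$ and by $\chi'$ for $H$, where $\chi,\chi'$ are the unitary characters appearing in the mixed models ($\chi_V\circ\det$ and $\chi_W\circ\det$ in [GT]). The symbol $\Theta$ is also used for smaller pairs with the same $\alpha$.

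Let $\mathbf W=W\otimes_{\mathbb R}\mathbb C$ if $\mathbb D\ne\mathbb H$. If $\mathbb D=\mathbb H$, let $\mathbf W$ be $W$ regarded as a complex space. Thus $\mathbf W$ is the standard representation, plus its dual when $\mathbb D=\mathbb C$. It carries an invariant nondegenerate bilinear form. Define $\mathbf V$ similarly.

Let $K,K'$ be the maximal compact subgroups. The Fock model is
$$\mathcal F=\mathrm{Sym}\Big(\bigoplus_jE_j\otimes E_j'\Big)\otimes\mathbb C_{(\gamma,\gamma')},\qquad \mathbf W=\bigoplus_jE_j,\quad\mathbf V=\bigoplus_jE_j',$$
where $(\gamma,\gamma')$ is the character of $K\times K'$ on the Gaussian. The summands are as follows.

- For $O(p,q)$ and $Sp(p,q)$: the positive and negative parts.
- For $Sp(2n,\mathbb R)$ and $O^*(2n)$: the standard representation of $U(n)$ and its dual.
- For $U(p,q)$: the standard representations of $U(p)$ and $U(q)$ and their duals.

### 2.2. The representations $\tau$ and $A(\tau)$

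Choose orthonormal vectors $w_1,\dots,w_\ell\in\bigcup E_j$ spanning an isotropic subspace, with dual vectors $w_i^*\in E_{j(i)}$. Their common orthogonal complement $\mathbf W_0$ comes from a subspace $W_0\subset W$, with isometry group $G_0$.

Let $T=U(1)^\ell$ act on $w_i,w_i^*$ with weights $e_i,-e_i$, and trivially on $\mathbf W_0$. An element $\xi=(\xi_1>\dots>\xi_\ell>0)$ of its complexified Lie algebra defines a parabolic subalgebra $\mathfrak q=\mathfrak l+\mathfrak u$, stable under the Cartan involution, with $L=T\times G_0$. Put $\varrho=\rho(\mathfrak u\cap\mathfrak p)-\rho(\mathfrak u\cap\mathfrak k)$.

For a representation $Z$ of $G_0$, let $\mathcal R_{\mathfrak q}(\lambda,Z)$ be the module cohomologically induced, in degree $\dim(\mathfrak u\cap\mathfrak k)$, from $\mathbb C_{\lambda-\rho(\mathfrak u)}\otimes Z$ [KV]. This normalization preserves infinitesimal characters. For an orthogonal group, we first twist $Z$ by the quadratic character that agrees on $K_0=K\cap G_0$ with $\wedge^{\rm top}(\mathfrak u\cap\mathfrak p)$.

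A *basic* representation is $\tau=\mathcal R_{\mathfrak q}(\lambda,\tau_0)$, where:

- $\lambda_1\ge\dots\ge\lambda_\ell\ge0$;
- either $W_0=0$, or $G$ is orthogonal and $\dim W_0\le2$;
- $\tau_0$ is a character of $G_0$ with $\tau_0^2=1$.

It is unitary and tempered, possibly reducible or zero. The Langlands classification in the form stated in §1 is that of Knapp–Zuckerman [KZ]; see [AB2] for metaplectic groups. For $O(p,q)$ it follows from the case of $SO(p,q)$ by Clifford theory. There $\tau_0$ distinguishes the two extensions when they exist (compare [P]).

Say that $\mathfrak q$ *fits* if there are orthonormal vectors $v_i\in E'_{j(i)}$ spanning an isotropic subspace of $\mathbf V$. They are unique up to $K'$. They define $\mathfrak q'$, $V_0$ and $L'=T'\times H_0$ as above. Put
$$A(\tau)=\mathcal R_{\mathfrak q'}\big(\lambda,\Theta(\tau_0)\big)\quad\text{if $\mathfrak q$ fits},\qquad A(\tau)=0\quad\text{otherwise}.$$
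Here $\Theta(\tau_0)$ is the trivial representation if $W_0=0$. If $\dim W_0=1$ it is the even or odd Weil representation. If $\dim W_0=2$ it is the classical lift of a character of $O(2)$ or $O(1,1)$.

### 2.3. Facts used

**(S1) Howe duality** [H]. For irreducible $\pi$, the representation $\Theta(\pi)$ is Casselman–Wallach. If nonzero, it has a unique irreducible quotient, which determines $\pi$. Its infinitesimal character is that of $\pi$, extended by a string depending only on $\alpha$ [Pr]. Since $\mathrm{Hom}_H(\Theta(M),M')=\mathrm{Hom}_{G\times H}(\omega\otimes M,M')$, the functor $\Theta$ is right exact.

**(S2) Harmonics** [H, §3], [KaV]. The $K'$-types $\sigma'_a$ are labelled by tuples $a=(a^j)$ of partitions. Up to the twist $\gamma'$, the type $\sigma_a'$ is the traceless part of $S_a(E')=\bigotimes_jS_{a^j}(E_j')$. The rows of $a$ give an extreme weight of $\sigma_a'$, up to a bounded error. The $K'$-harmonics of this type are homogeneous, and
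$$\mathcal H(K')_{\sigma'_a}=S_a(E)\otimes\gamma\otimes\sigma'_a,\qquad \mathcal F_{\sigma'_a}=U(\mathfrak g)\,\mathcal H(K')_{\sigma'_a}.$$
Hence
$$[\Theta(M):\sigma_a']\le\dim\mathrm{Hom}_K\big(S_a(E)\otimes\gamma\otimes M,\mathbb C\big).\tag{2.1}$$
The same holds with $G$ and $H$ exchanged. The joint harmonics form a multiplicity-free sum $\bigoplus\sigma\otimes\sigma'$, in which $\sigma$ and $\sigma'$ determine each other. Polynomials of degree $j$ are spanned by joint harmonics, modulo the $(\mathfrak g\oplus\mathfrak h)$-module generated by lower degrees.

**(S3) Exponents** [BW, Ch. IV], [W, Ch. 4, 5, 15]. The kernel of the map from a standard module to its Langlands quotient has composition factors with strictly shorter exponent vectors. These lie in the convex hull of the Weyl orbit of the original vector.

Langlands exponents bound the exponents of Jacquet modules and the growth of matrix coefficients. We use three instances.

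- If $\pi$ is a quotient of $\delta\rtimes M$, then $e(\pi)$ is at least the exponent of $\delta$.
- In a normalized Jacquet module of $\delta_1\times\dots\times\delta_r$ for a maximal parabolic, the central exponents of the first block are at least $\min s_i$.
- If all composition factors of $M$ have $e(\pi)<e$, its smooth matrix coefficients are bounded, continuously in the vectors, by the spherical function with parameter $(e,\dots,e)$.

**(S4) Cohomological induction** [KV, Ch. V, VIII, XI], [V2, Ch. 8]. Fix the infinitesimal character of $Z$, and let $\lambda$ be sufficiently dominant.

- The functor $\mathcal R_{\mathfrak q}(\lambda,\cdot)$ is exact and takes irreducibles to irreducibles. The other cohomological degrees vanish.
- On each $K$-type, the largest eigenvalue of $\xi$ is at least $\langle\lambda+\varrho,\xi\rangle$. The $K$-types with equality form the *bottom layer*.
- For large $\lambda$, a given $K_0$-type $\sigma_0$ of $Z$ gives a bottom layer $K$-type of the same multiplicity, with top $\xi$-eigenspace $\mathbb C_{\lambda+\varrho}\otimes\sigma_0$.
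- If $\delta$ is a character of $GL_1(\mathbb R)$, then $\mathcal R(\lambda,\delta\rtimes Z)$ and $\delta'\rtimes\mathcal R(\lambda,Z)$ have the same composition factors, where $\delta'/\delta$ is a quadratic character.

**(S5) Lowest $K$-types** [V1], [V2, Ch. 6]. Let an irreducible representation have Langlands parameter with compact part $\Lambda$ and continuous part $\zeta$. Thus $\Lambda$ is a weight of a maximal torus of $K$, and the infinitesimal character is $(\Lambda,\zeta)$. There is a constant $C$, depending only on the group, such that:

- some $K$-type has an extreme weight within $C$ of $\Lambda$;
- every $K$-type has an extreme weight $\mu$ with $\langle\mu,\Lambda\rangle\ge|\Lambda|^2-C|\Lambda|$.

If $\Lambda$ is positive on the roots of $\mathfrak u$, the representation is a subquotient of the module cohomologically induced from a standard module of $L$ with the same parameter.

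For full orthogonal groups, (S3)–(S5) follow from the connected case by Clifford theory.

### 2.4. The pairing

Let $\alpha\ge0$. In the Schrödinger model one sees that, on the positive Weyl chamber, smooth matrix coefficients of $\omega$ are $O(\prod_i\nu(a_i)^{-n_V/2})$. The largest coordinate of $\rho_G$ is $n_V/2-c$. So by (S3), for $M\in\mathcal C$ the integral
$$\int_G\langle\omega(g)\phi,\phi'\rangle\langle gu,u'\rangle\,dg$$
converges absolutely and is continuous in all four vectors. It defines a natural map
$$\beta_M:\Theta(M)\longrightarrow\Xi(M):=\bar\Theta(M^\vee)^\vee .$$
The functor $\Xi$ is left exact. The same estimate shows that smooth matrix coefficients of $\omega$ lie in $L^2(G)$.

## 3. The translation principle

Let $\Omega$ be the Casimir element for the form $\frac12\mathrm{tr}_{\mathbf W}$. It acts by $|\lambda|^2-|\rho|^2$ at infinitesimal character $\lambda$. Let $F_xM$ be the generalized $x$-eigenspace of
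$$\mathsf X_M=\tfrac12\big(\Omega_{\mathbf W\otimes M}-1\otimes\Omega_M\big)$$
on $\mathbf W\otimes M$. Thus $F_x$ moves a coordinate of the infinitesimal character from $x-\frac12$ to $x+\frac12$, up to sign. Define $F_x$ for $H$ using $\mathbf V$.

**Theorem 3.1.** *If $x\ne\alpha/2$, then $\Theta(F_xM)\cong F_x\Theta(M)$. If moreover $M,F_xM\in\mathcal C$ and $\beta_M$ is injective, then $\beta_{F_xM}$ is injective.*

*Proof.* We construct continuous $G\times H$-maps
$$\Phi:\omega\otimes\mathbf W\to\mathbf V\otimes\omega,\qquad\Psi:\mathbf V\otimes\omega\to\omega\otimes\mathbf W$$
such that
$$\Psi\Phi=\mathsf P+\tfrac12n_V,\qquad\Phi\Psi=-\mathsf P'-\tfrac12n_W.\tag{3.1}$$
Here $\mathsf P=\sum_k B_k\otimes B^k$ for dual bases of $\mathfrak g$, and $\mathsf P'$ is the analogous operator for $\mathfrak h$.

Suppose $\mathbb D\ne\mathbb C$, and put $\eta=\eta_W$. The space $\mathbf W\otimes\mathbf V$ acts on $\omega$ through the Heisenberg algebra. After scaling, $[w\otimes v,w'\otimes v']=(w,w')(v,v')$. Choose bases of $\mathbf W$ and $\mathbf V$ with $(x_a,x^{a'})=\delta_{aa'}$ and $(y_i,y^{i'})=\delta_{ii'}$. Put
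$$\Phi(\phi\otimes w)=\sum_iy^i\otimes(w\otimes y_i)\phi,\qquad\Psi(v\otimes\phi)=-\eta\sum_a(x_a\otimes v)\phi\otimes x^a.$$
Define $B_{u,w}\in\mathfrak g$ by $B_{u,w}z=(w,z)u-\eta(u,z)w$. Splitting each product into its symmetrization and half its commutator gives
$$\sum_i(u\otimes y^i)(w\otimes y_i)=\omega(B_{u,w})-\tfrac12\eta\, n_V(u,w).$$
For $B\in\mathfrak g$ we have $\frac12\mathrm{tr}(B_{u,w}B)=-\eta(u,Bw)$. Hence
$$\sum_aB_{x_a,w}\otimes x^a=-\eta\sum_kB_k\otimes B^kw.$$
This proves the first identity of (3.1). The second follows by exchanging $W$ and $V$.

Suppose $\mathbb D=\mathbb C$. Choose Weyl algebra generators $z_{ai},\partial_{ai}$ such that the matrix units of the two Lie algebras act by
$$\sum_iz_{ai}\partial_{a'i}+\tfrac12n_V\delta_{aa'},\qquad\sum_az_{ai}\partial_{ai'}+\tfrac12n_W\delta_{ii'}.$$
Put
$$\Phi(\phi\otimes x_a)=\sum_iy_i^*\otimes z_{ai}\phi,\qquad\Psi(y_i^*\otimes\phi)=\sum_a\partial_{ai}\phi\otimes x_a,$$
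$$\Phi(\phi\otimes x_a^*)=\sum_iy_i\otimes\partial_{ai}\phi,\qquad\Psi(y_i\otimes\phi)=-\sum_az_{ai}\phi\otimes x_a^*.$$
Then (3.1) follows from $[\partial_{ai},z_{ai}]=1$.

The Casimir element acts on $\mathbf W$ by $n_W-\eta_W$, and on $\mathbf V$ by $n_V-\eta_V$. So (3.1) reads
$$\Psi\Phi=\tfrac\alpha2+\tfrac12(\Omega_{\omega\otimes\mathbf W}-\Omega_\omega),\qquad\Phi\Psi=\tfrac\alpha2-\tfrac12(\Omega^H_{\mathbf V\otimes\omega}-\Omega^H_\omega).$$
Tensor with $M$ and take $G$-coinvariants. There $\Omega_{\omega\otimes\mathbf W}=\Omega_M$ and $\Omega_\omega=\Omega_{\mathbf W\otimes M}$. We obtain maps $\Theta(\mathbf W\otimes M)\rightleftarrows\mathbf V\otimes\Theta(M)$ with composites
$$\tfrac\alpha2-\Theta(\mathsf X_M)\qquad\text{and}\qquad\tfrac\alpha2-\mathsf X_{\Theta(M)}.$$
They induce isomorphisms between the generalized $x$-eigenspaces for every $x\neq\alpha/2$.

Finally, let $u\in\omega\otimes F_xM$ represent an element of $\ker\beta_{F_xM}$. The map $\Phi$ has a continuous equivariant transpose, again given by Heisenberg operators. Moving $\Phi$ across the pairing under the integral shows that $\Phi u$ represents an element of $\mathbf V\otimes\ker\beta_M=0$. Applying $\Psi$ shows that the class of $u$ is zero. ∎

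If $\alpha\ge0$, the exceptional value is nonnegative. So $\Theta$ commutes with every $F_x$ with $x<0$. These are the functors that move a coordinate towards the origin.

## 4. Parabolic induction

In this section $\alpha$ may have either sign. Let $W=X\oplus W_1\oplus X^*$, with $X$ isotropic of dimension $k$. Let $P=(GL(X)\times G_1)U$ be the stabilizer of $X$. Let $m=\delta_1\times\dots\times\delta_r$ be a representation of $GL(X)$, with the exponents $s_i$ in any order. Put $t=(\alpha+dk)/2$.

We use the mixed model $\omega=\mathcal S(\mathrm{Hom}(X,V))\otimes\omega_{W_1,V}$ [K]. In it:

- $g\in GL(X)$ sends $\phi(x)$ to $\chi(g)\nu(g)^{n_V/2}\phi(xg)$;
- the subgroup $U_2\subset U$ fixing $W_1$ acts at $x$ by the character given by the Gram matrix of $x$;
- where the Gram matrix vanishes, $n\in U/U_2=\mathrm{Hom}(W_1,X)$ acts through the Heisenberg element $x\circ n$.

We have $\delta_P^{1/2}=\nu^{(n_W-\eta_W-dk)/2}$. By Frobenius reciprocity, $\Theta(m\rtimes M)$ is therefore the space of Hausdorff $P$-coinvariants of $\omega\otimes m\otimes M$, where $GL(X)$ acts by
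$$\phi\otimes v\longmapsto\nu(g)^t\phi(\,\cdot\,g)\otimes m(g)v.\tag{4.1}$$
Let $\mathcal I\subset\mathrm{Hom}(X,V)$ be the open set of injective maps.

**Lemma 4.1.** *Suppose all $s_i>-c$. Let $E$ be a Fréchet space with trivial action. A continuous functional on $\mathcal S(\mathrm{Hom}(X,V))\otimes m\otimes E$ that is invariant under (4.1) and vanishes on $C_c^\infty(\mathcal I)$ is zero.*

*Proof.* Suppose not, and let $k'<k$ be the largest rank occurring in its support. Along the rank $k'$ stratum the functional has finite transversal order $j$. Its leading term is a nonzero invariant functional on sections of the $j$th symmetric power of the conormal bundle, tensored with $m\otimes E$.

The stratum fibres over a Grassmannian by $x\mapsto\ker x$. Apply Frobenius descent at a subspace $X'$, with stabilizer $P'\subset GL(X)$. This gives a nonzero functional on the fibre, invariant under the action of $P'$ twisted by $\delta_{P'}^{-1}$.

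The unipotent radical of $P'$ fixes each point $x$ of the fibre. It also acts trivially on the normal space $\mathrm{Hom}(X',V/xX)$. So the functional factors through the Jacquet module of $m$.

A positive scalar $a\in GL(X')$ also fixes the fibre pointwise. It acts on the $j$th conormal power by $a^j$, and $\delta_{P'}(a)=\nu(a)^{dk'}$. Its generalized eigencharacters are thus
$$a^j\,\nu(a)^{\,t-dk'/2+s},$$
where $\mathrm{Re}\,s\ge\min s_i$ by (S3). Since $t-dk'/2\ge c$, none of them is trivial. This is a contradiction. ∎

(For general linear groups, compare [FSX].)

Suppose $V=Y\oplus V_1\oplus Y^*$ with $Y$ isotropic of dimension $k$ and stabilizer $Q$. Fix an isomorphism $y:X\to Y$. Restrict to $\mathrm{Hom}(X,Y)$, and evaluate at $0$ in the mixed model of $\omega_{W_1,V}$. This gives a map
$$\mathrm{ev}:\omega\to\mathcal S(\mathrm{Hom}(X,Y))\otimes\omega_{W_1,V_1}.$$
Both unipotent radicals act trivially on the target. An element $g'\in GL(Y)$ sends $\phi(x)$ to $\chi'(g')\nu(g')^{n_{W_1}/2}\phi(g'^{-1}x)$.

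Intrinsically, ev is the map to coinvariants for the isotropic subspace
$$\mathrm{Hom}(W_1,Y)\oplus\mathrm{Hom}(X^*,V_1)\oplus\mathrm{Hom}(X^*,Y)$$
of $\mathrm{Hom}(W,V)$. Exchanging $W$ and $V$ therefore changes ev only by the Fourier transform from $\mathrm{Hom}(X,Y)$ to $\mathrm{Hom}(Y,X)$.

For $h\in H$ define
$$\kappa(\phi\otimes v\otimes u)(h)=\int_{GL(X)}\nu(g)^t\,m(g)v\otimes\big[\mathrm{ev}(\omega(h)\phi)(yg)\otimes u\big]\,dg,\tag{4.2}$$
where brackets denote the class in $\Theta(M)$. Paired with a smooth dual vector, this is a Godement–Jacquet integral at the point $(\alpha+1)/2$. It converges absolutely and continuously when all $s_i>-c$ [GJ]. Since $\nu^{t+n_{W_1}/2}=\delta_Q^{1/2}$, it defines an invariant pairing of $\Theta(m\rtimes M)$ with $(m\rtimes\Theta(M))^\vee$. So it defines a map
$$\kappa:\Theta(m\rtimes M)\to m\rtimes\Theta(M).$$

**Proposition 4.2.**

1. *If all $s_i>-c$, then $\kappa$ is an isomorphism. If there is no such $Y$, then $\Theta(m\rtimes M)=0$.*
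2. *Suppose $\alpha\ge0$, all $|s_i|<c$, and $M\in\mathcal C$. Under $\kappa$ and its analogue $\bar\kappa$ for $\bar\omega$, the map $\beta_{m\rtimes M}$ is a nonzero constant times $m\rtimes\beta_M$. The constant depends only on Haar measures.*

*Proof.* (1) Let $M'$ be a representation of $H$. Consider the $P\times H$-invariant functionals on $\omega\otimes m\otimes M\otimes M'^\vee$. By Lemma 4.1, they are determined by their restrictions to $\mathcal I$.

On $\mathcal I$ the Gram map is a submersion. So $U_2$-invariance makes such a restriction a distribution on the submanifold $\mathcal N$ of injections with isotropic image. If $\mathcal N$ is empty we are done.

Otherwise $H$ is transitive on $\mathcal N$ by Witt's theorem. By Frobenius descent, the distribution is the integral over $\mathcal N$ of the translates of a quasi-invariant functional on the fibre at $y$. Invariance under $U$ makes this functional factor through $\omega_{W_1,V}\to\omega_{W_1,V_1}$. Invariance under $G_1$ makes it factor through $\Theta(M)$. The remaining condition is $Q$-equivariance.

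Thus the invariant distributions on $\mathcal I$ correspond bijectively to $\mathrm{Hom}_H(m\rtimes\Theta(M),M')$. Since $\mathcal N=K'y\,GL(X)$, the correspondence is composition with (4.2). Since (4.2) converges for all Schwartz functions, each of these distributions extends. So $\kappa$ induces a bijection on $\mathrm{Hom}_H(\cdot,M')$ for every $M'$, and is an isomorphism.

(2) By the Iwasawa decomposition, $\beta_{m\rtimes M}$ is given on $P$-coinvariants by
$$\int_P\langle\omega(p)\phi,\phi'\rangle\,\langle p(v\otimes u),v'\otimes u'\rangle\,\delta_P^{1/2}(p)\,d_lp .$$
This is absolutely convergent and continuous. Indeed, bounding the second coefficient by a spherical function of the Levi factor reduces it to the integral of §2.4 for a spherical function of $G$. By Lemma 4.1, applied in each variable, it suffices to compare the two pairings for $\phi,\phi'$ compactly supported in $\mathcal I$.

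For these, Fourier inversion on $U_2$ and then on $U/U_2$ gives
$$\int_U\langle\omega(n)\phi,\phi'\rangle\,dn=C\int_{K'}\int_{GL(X)}\big\langle\mathrm{ev}(h\phi)(yg'),\mathrm{ev}(h\phi')(yg')\big\rangle\,\nu(g')^{2t}\,dg'\,dh,$$
with $C>0$. The power $2t$ is forced by equivariance under $GL(X)$.

Now integrate over $GL(X)\times G_1$. The integral over $G_1$ gives $\beta_M$. In the integral over $g_1\in GL(X)$, substitute $g=g'g_1$. The integrals over $g$ and $g'$ become the integrals (4.2) for $\kappa$ and $\bar\kappa$. The remaining integral over $K'$ is the pairing of the induced representations. ∎

## 5. Basic representations

From now on $\alpha\ge0$. Fix $\mathfrak q$, and let $\tau=\mathcal R_{\mathfrak q}(\lambda,\tau_0)$ be basic. Call $\lambda$ *very regular* if
$$\lambda=N(\ell,\ell-1,\dots,1)+O(\sqrt N)$$
with $N$ large. All implied constants are independent of $N$.

**Lemma 5.1.** *If $\mathfrak q$ fits, then $\varrho_i'-\gamma_i'=\varrho_i+\gamma_i$ for $1\le i\le\ell$. On $K_0'$, the character $\gamma'-\varrho'$ is the Gaussian character of the pair $(W_0,V_0)$.*

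*Proof.* The weight $(\gamma,\gamma')$ is half the sum of the weights of $\bigoplus E_j\otimes E_j'$. We count compact and noncompact roots.

Suppose $\mathbb D\ne\mathbb C$. One of the two groups has the form $O(p,q)$ or $Sp(p,q)$. For that group, let $\epsilon_i=\pm1$ be the sign of the summand containing the $i$th chosen vector. Let $2h_0$ be the signature of the complement ($\mathbf W_0$ or $\mathbf V_0$). The $i$th coordinates of the $\varrho$-shifts of this group and of the other group are, respectively,
$$1-d-\epsilon_i\Big(h_0+\sum_{l>i}\epsilon_l\Big),\qquad 2-d+\epsilon_i\sum_{l<i}\epsilon_l .$$
The second minus the first is $\epsilon_i(h_0+\sum_l\epsilon_l)$. This equals $\gamma_i'$ if the other group is $H$, and $-\gamma_i$ if it is $G$. The Gaussian character of the first group is trivial.

Suppose $\mathbb D=\mathbb C$. Let $\epsilon_i,\epsilon_i'$ be the signs of the $i$th lines in $W,V$. Then
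$$2\varrho_i=-\epsilon_i\sum_{l>i}\epsilon_l+\epsilon_i'\sum_{l<i}\epsilon_l',\qquad 2\varrho_i'=-\epsilon_i'\Big(\mathrm{sig}\,V_0+\sum_{l>i}\epsilon_l'\Big)+\epsilon_i\sum_{l<i}\epsilon_l.$$
Also $2\gamma_i=-\epsilon_i'\,\mathrm{sig}\,V$ and $2\gamma_i'=\epsilon_i\,\mathrm{sig}\,W$. The first assertion follows.

On $K_0'$, the shift $\varrho'$ is trivial for $H=O(r,s)$ and $Sp(r,s)$. It is $\det^{\sum\epsilon_l}$ for $Sp(2n,\mathbb R)$ and $O^*(2n)$. It is $\det^{\mathrm{sig}W/2}\otimes\det^{-\mathrm{sig}W/2}$ for $U(r,s)$. In each case this is the contribution of $W_0^\perp$ to $\gamma'$. ∎

**Lemma 5.2.** *Let $\lambda$ be very regular. If $\mathfrak q$ does not fit, then $\Theta(\tau)=0$.*

*If $\mathfrak q$ fits, every composition factor of $\Theta(\tau)$ is $\mathcal R_{\mathfrak q'}(\lambda,Z)$, where $Z$ is irreducible with the infinitesimal character corresponding to $\tau_0$. For each fixed label $a_0$ of a $K_0'$-type and $N$ large,*
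$$\sum_Z\,[Z:\sigma'_{a_0}]\le\dim\mathrm{Hom}_{K_0}\big(S_{a_0}(E\cap\mathbf W_0)\otimes\tau_0,\mathbb C\big),\tag{5.1}$$
*where the sum runs over composition factors with multiplicity.*

*If $\dim W_0\le1$, then $\Theta(\tau)$ is $0$ or $A(\tau)$.*

*Proof.* For a label $a$, let $a(i)$ be the $l$th row of $a^{j(i)}$, where $i$ is the $l$th index with that value of $j(i)$.

The positive eigenvalues of $-\xi$ on $E_j$ are the $\xi_i$ with $j(i)=j$. So the eigenvalues of $-\xi$ on $S_a(E)$ are at most $\sum a(i)\xi_i$. The eigenspace for this value is $S_{a_0}(E\cap\mathbf W_0)$, where $a_0$ consists of the remaining rows of $a$. By (2.1) and (S4), every $K'$-type $\sigma_a'$ of $\Theta(\tau)$ satisfies
$$\sum_ia(i)\,\xi_i\ \ge\ \sum_i(\lambda_i+\varrho_i+\gamma_i)\,\xi_i.\tag{5.2}$$

Let $\Pi$ be a composition factor, with parameter $(\Lambda,\zeta)$. By (S1), its infinitesimal character is real and consists of $\lambda$ and bounded coordinates. So $|\Lambda|\le|\lambda|+O(1)$. Choose a $K'$-type $\sigma'_a$ of $\Pi$ with an extreme weight near $\Lambda$, as in (S5). The sum of the squares of all rows of $a$ is then at most $|\lambda|^2+O(N)$.

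Taking $\xi=\lambda$ in (5.2) gives $\sum a(i)\lambda_i\ge|\lambda|^2-O(N)$. Consequently
$$a(i)=\lambda_i+O(\sqrt N),$$
and all other rows are $O(\sqrt N)$.

In particular every $a(i)\ge2$. Labels obey the following restrictions:

- for $O(r)$, the first two columns have total length at most $r$;
- for $Sp(r)$, there are at most $r$ rows;
- for $U(r)$, the two partitions have at most $r$ rows in total.

These say precisely that there is room for the vectors $v_i$. So $\mathfrak q$ fits.

After conjugation, $\Lambda=(\lambda,0)+O(\sqrt N)$. By (S5), $\Pi$ comes by cohomological induction from $\mathfrak q'$. The first $\ell$ coordinates of $\Lambda$ are then coordinates of the infinitesimal character, so they equal the $\lambda_i$. By (S4), $\Pi=\mathcal R_{\mathfrak q'}(\lambda,Z)$. Here $Z$ lies in a finite set independent of $N$, because its infinitesimal character is fixed.

Now consider the bottom layer $K'$-type attached to $\sigma'_{a_0}$. By Lemma 5.1, its label has
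$$a(i)=\lambda_i+\varrho_i'-\gamma_i'=\lambda_i+\varrho_i+\gamma_i,$$
and its remaining rows are $a_0$. So equality holds in (5.2). Only the bottom layer of $\tau$ can therefore contribute to (2.1). An invariant pairing with it is determined by its restriction to the extreme $\xi$-eigenspaces. This proves (5.1).

Since the set of possible $Z$ is finite, for large $N$ we conclude that any $Z$ that occurs has only $K_0'$-types allowed by (5.1).

If $W_0=0$, only the trivial type is allowed, and only once. So there is at most one composition factor, and its $Z$ is trivial.

If $\dim W_0=1$, the allowed labels consist of one row, of a length $j$ with $(-1)^j=\tau_0(-1)$. Each is allowed once. So $Z$ is a lowest weight module, for the appropriate choice of complex structure. Its infinitesimal character forces the smallest $j$ to satisfy $j-\frac12=\pm\frac12$. Hence $Z=\Theta(\tau_0)$, and it occurs at most once. ∎

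**Lemma 5.3.** *Suppose $\dim W_0\le1$ and $\mathfrak q$ fits. For every large integer $N$ there are a very regular $\lambda$ and a character $\tau_0$ with $\beta_\tau\ne0$.*

*Proof.* Here $T$ is a compact Cartan subgroup of the identity component of $G$. Consider the Fock variables $z_i=w_i^*\otimes v_i$, and the unit vector
$$\phi=\text{const}\cdot\prod_iz_i^{N(\ell+1-i)}.$$
Its $T$-weight is $\mu_0=-N(\ell,\dots,1)+O(1)$.

Complete the $z_i$ to an orthonormal basis of weight vectors. A root vector $B\in\mathfrak g$ acts by a quadratic expression in creation and annihilation operators. No term of $B$ has both factors among the $z_i,\partial/\partial z_i$. Indeed, such a term commutes with $T'$ only if it also commutes with $T$. Hence $\|B\phi\|^2=O(N)$.

The unitary Weil representation is tempered for $G$, by §2.4. Decompose it as a direct integral. For a set of components $\pi'$ of positive measure, there is a unit vector $u$ of weight $\mu_0$ with $\sum_B\|Bu\|^2=O(N)$, where $B$ runs over a basis of root vectors.

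The Casimir eigenvalue of such a $\pi'$ is $|\mu_0|^2+O(N)$. So is the expected value on $u$ of the Casimir element of $K$. Thus some $K$-type containing the weight $\mu_0$ has an extreme weight $\mu$ with
$$|\mu|^2\le|\mu_0|^2+O(N),\qquad\langle\mu,\mu_0\rangle\ge|\mu_0|^2.$$
Therefore $\mu=\mu_0+O(\sqrt N)$.

Let $(\Lambda,\zeta)$ be the parameter of $\pi'$. Since $\zeta$ is imaginary, $|\Lambda|^2\ge|\mu|^2-O(N)$. After conjugating $\Lambda$, (S5) gives $\langle\mu,\Lambda\rangle\ge|\Lambda|^2-C|\Lambda|$. This implies first $|\Lambda|=O(N)$, and then $|\mu-\Lambda|^2=O(N)$.

So $\Lambda$ is regular, and $\pi'$ is a discrete series representation. Its contragredient is $\tau=\mathcal R_{\mathfrak q}(\lambda,\tau_0)$ with $\lambda$ very regular. There are only countably many discrete series, so one such $\pi'$ is a direct summand of the unitary Weil representation. Matrix coefficients of $\omega$ are square integrable, so Schur orthogonality gives $\beta_\tau\ne0$. ∎

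**Proposition 5.4.** *For every basic $\tau$, we have $\Theta(\tau)\cong A(\tau)$, and $\beta_\tau$ is injective.*

*Proof.* **Step 1: reduction to very regular $\lambda$.** By the Mackey isomorphisms, tensoring with $\mathbf W$ commutes with the derived Zuckerman functors. The produced module for $(\lambda,Z)$, tensored with $\mathbf W$, is filtered by the produced modules for
$$(\lambda\pm e_i,Z)\qquad\text{and}\qquad(\lambda,\mathbf W_0\otimes Z).$$
On these pieces the operator $\mathsf X$ has, respectively, the eigenvalue $\frac12\pm\lambda_i$ and the eigenvalues of $\mathsf X_Z$. The same holds for $H$.

For $Z=\tau_0$, the eigenvalues of $\mathsf X_Z$ lie in $\{0,\frac12\}$. For $Z=\Theta(\tau_0)$ they lie in $\{0,\frac12,\frac\alpha2\}$, by Theorem 3.1. All of these are nonnegative.

Suppose $\lambda_i\ge1$ differs from the other coordinates. Then $x=\frac12-\lambda_i$ is negative and occurs on exactly one piece. So, in every cohomological degree,
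$$F_x\mathcal R_{\mathfrak q}(\lambda,\tau_0)=\mathcal R_{\mathfrak q}(\lambda-e_i,\tau_0),\qquad F_x\mathcal R_{\mathfrak q'}(\lambda,\Theta(\tau_0))=\mathcal R_{\mathfrak q'}(\lambda-e_i,\Theta(\tau_0)).$$
By Theorem 3.1, the proposition for $\lambda$ implies it for $\lambda-e_i$.

Any dominant parameter is reached by such steps from any sufficiently large very regular one: lower the last coordinate to its target, then the preceding one, and so on. So it suffices, for each $\tau_0$, to treat one sequence of very regular $\lambda$ with $N\to\infty$. The argument also shows that the other cohomological degrees always vanish.

**Step 2: $\dim W_0\le1$.** If $\mathfrak q$ does not fit, use Lemma 5.2. Otherwise Lemmas 5.2 and 5.3 give a very regular $\lambda$ and a $\tau_0$ such that $\Theta(\tau)=A(\tau)$ is irreducible and $\beta_\tau\ne0$. Hence $\beta_\tau$ is injective.

If $\dim W_0=1$, we must also treat the other character of $O(1)$. For $\alpha>0$, apply Theorem 3.1 with $x=0$, both to $(W,V)$ and to $(W_0,V_0)$. By the filtration in Step 1, $F_0$ replaces $\tau_0$ by $\tau_0\otimes\det$ on both sides. For $\alpha=0$ we have $V_0=0$. Then $A(\tau)=0$ for $\tau_0=\det$, and $\Theta(\tau)=0$ by Lemma 5.2.

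By Step 1, the proposition now holds whenever $\dim W_0\le1$.

**Step 3: $\dim W_0=2$.** Here $H$ is symplectic, $\mathfrak q$ fits, and $V_0\ne0$. Let $\lambda$ be very regular, and put $\tau^-=\mathcal R_{\mathfrak q}(\lambda,\tau_0\otimes\det)$. We claim that $\beta$ is injective on $\tau\oplus\tau^-$, and that
$$[\Theta(\tau)]+[\Theta(\tau^-)]=[A(\tilde\tau)]+[A(\tilde\tau^-)]\neq0\tag{5.3}$$
for some $\tilde\tau=\mathcal R_{\mathfrak q}(\lambda,\tilde\tau_0)$.

If $W_0$ is definite, then $\tau\oplus\tau^-$ is the basic representation with parameter $(\lambda,0)$ and zero complement. The claim follows from Step 2, applied to $W$ and to $W_0$, and induction in stages.

If $W_0$ is split, then $\tau_0\oplus(\tau_0\otimes\det)$ is induced from a quadratic character of $GL_1(\mathbb R)$. By (S4) and unitarity, $\tau\oplus\tau^-\cong\delta\rtimes\mathcal R(\lambda,1)$ with $\delta$ quadratic. The claim follows from Step 2, Proposition 4.2, and (S4) for $H$.

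It remains to match the terms of (5.3). The representation $S_{a_0}(E\cap\mathbf W_0)$ contains at most one character of $K_0$. Indeed, in the split case it has dimension at most one. In the definite case it is zero or the restriction to $O(2)$ of an irreducible representation of $GL_2$.

Take a $K_0'$-type of a nonzero $\Theta(\tilde\tau_0)$. By (2.1), the character in question is $\tilde\tau_0$. So (5.1) shows that a nonzero $A(\tilde\tau)$ can contribute to $\Theta(\tau)$ only if $\tilde\tau_0=\tau_0$. The same holds for the other terms of (5.3). Hence $[\Theta(\tau)]=[A(\tau)]$.

For $W=W_0$ we have just shown that $\beta_{\tau_0}$ is injective. So $\Theta(\tau_0)$ is irreducible or zero by Lemma 6.1 below, whose proof is independent of this section. Thus $A(\tau)$ is irreducible or zero, and $\Theta(\tau)\cong A(\tau)$. Step 1 finishes the proof. ∎

## 6. Proof of Theorem A

The following lemma is essentially He's irreducibility theorem [He]. Its proof uses Howe's cyclicity argument, as in Geng–Wu [GW].

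**Lemma 6.1.** *If $\pi\in\mathcal C$ is irreducible and $\beta_\pi$ is injective, then $\Theta(\pi)$ is irreducible or zero.*

*Proof.* Suppose $\Theta(\pi)\ne0$. Pass to Harish-Chandra modules, and consider the surjection $\mathcal F\to\pi^\vee\otimes\Theta(\pi)$.

Let $\sigma$ be a $K$-type of $\pi^\vee$ of minimal degree in $\mathcal F$. All polynomials of smaller degree map to zero. By (S2), $\sigma$ has a partner $\sigma'$ in the joint harmonics. Moreover $\mathcal H(K)_\sigma$ and $\mathcal H(K')_{\sigma'}$ have the same image $\sigma\otimes\sigma'\otimes u$, for a single tensor
$$u\in\mathrm{Hom}_K(\sigma,\pi^\vee)\otimes\mathrm{Hom}_{K'}(\sigma',\Theta(\pi)).$$

Since $\mathcal F_{\sigma'}=U(\mathfrak g)\mathcal H(K')_{\sigma'}$, every element of the second factor is a contraction of $u$ with a linear form on the first. Since $\mathcal F_\sigma=U(\mathfrak h)\mathcal H(K)_\sigma$, every nonzero contraction generates $\Theta(\pi)$. So $\sigma'$ generates $\Theta(\pi)$, and no proper submodule contains it.

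In the same way, $\sigma'^\vee$ generates $\bar\Theta(\pi^\vee)$. So every nonzero submodule of $\Xi(\pi)$ contains $\sigma'$. Since $\Theta(\pi)$ embeds in $\Xi(\pi)$, it is irreducible. ∎

**Proof of Theorem A(1).** Combine Propositions 4.2(1) and 5.4.

**Proof of Theorem A(2).** By Propositions 4.2(2) and 5.4, $\beta_S$ is injective for every standard module $S\in\mathcal C$.

Let $0\to M'\to M\to M''\to0$ be exact in $\mathcal C$. Since $\Theta$ is right exact and $\Xi$ is left exact, the snake lemma gives an exact sequence
$$\ker\beta_{M'}\to\ker\beta_M\to\ker\beta_{M''}\to\mathrm{coker}\,\beta_{M'}\to\mathrm{coker}\,\beta_M\to\mathrm{coker}\,\beta_{M''}.\tag{6.1}$$
In particular, bijectivity of $\beta$ is preserved under extensions.

We prove that $\beta_\pi$ is bijective for irreducible $\pi\in\mathcal C$, for $\omega$ and $\bar\omega$ simultaneously. We use induction on the length of the exponent vector. This is legitimate because there are finitely many irreducibles with a given infinitesimal character.

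Let $0\to M'\to S\to\pi\to0$ be the standard presentation. By (S3) and induction, $\beta_{M'}$ is bijective. As $\beta_S$ is injective, (6.1) shows that $\beta_\pi$ is injective. The same argument applies to $\pi^\vee$ and $\bar\omega$. The map for that pair is the transpose of $\beta_\pi$. So $\beta_\pi$ is bijective.

Thus $\Theta\cong\Xi$ on $\mathcal C$, and this functor is exact. Lemma 6.1 gives irreducibility. The character formula follows from part 1.

**Proof of Theorem A(3).** We have $e(\pi_1)\le b<c$. By Proposition 4.2 and part 2,
$$\Theta(m\rtimes\pi_1)=m\rtimes\Pi_1,\qquad\Pi_1=\theta(\pi_1).$$
If this vanishes, so does its quotient $\Theta(\pi)$. Assume it is nonzero.

Suppose $s=e(\Pi_1)>b$. Then $\Pi_1^\vee$ is a quotient of some $\delta\rtimes M'$, where $\delta$ has exponent $s$. Since $s>(\alpha-d)/2$, Proposition 4.2(1) applies with $G$ and $H$ exchanged. It shows that $\pi_1^\vee$ is a quotient of some $\delta'\rtimes M$, with $\delta'$ a unitary twist of $\delta$. By (S3), $e(\pi_1)\ge s$, which is a contradiction.

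So $e(\Pi_1)\le b$. Hence $m\rtimes\Pi_1$ is a quotient of a standard module, and has a unique irreducible quotient $\Pi=L(m;\Pi_1)$. We have shown, for every $\pi$, that $\theta(\pi)$ is zero or is given by the stated formula.

By right exactness, $\Pi=\theta(\pi')$ for some composition factor $\pi'=L(m';\pi_1')$ of $m\rtimes\pi_1$. By what was just shown, $\Pi=L(m';\theta(\pi_1'))$. By uniqueness of Langlands data, $m'$ and $m$ have the same factors, and $\theta(\pi_1')=\theta(\pi_1)$. Howe duality gives $\pi_1'=\pi_1$. Hence $\pi'=\pi$ and $\theta(\pi)=\Pi$. ∎

**Proof of Corollary B.** By (S3) and exactness, $[B_i]$ is $[\theta(\pi_i)]$ plus a nonnegative combination of the $[\theta(\pi_j)]$ with $j<i$. The nonzero $\theta(\pi_j)$ are distinct irreducibles. This proves the first statement.

It also shows that $[B_1],\dots,[B_i]$ and $[\theta(\pi_1)],\dots,[\theta(\pi_i)]$ have the same span. The class of an irreducible is the class of its standard module plus earlier terms. So the pivots of this span are the parameters of the nonzero $\theta(\pi_j)$ with $j\le i$. ∎

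## 7. Proof of Theorem C

Now $d=1$, so $c=(\alpha+1)/2$. We use the following properties of doubling integrals [LR, Y].

- For an irreducible representation and standard sections, $\mathcal Z(s)/L(s+\frac12,\pi)$ is entire.
- The $L$-factor is multiplicative along Langlands data, each $\delta_i$ contributing $L(s,\delta_i)L(s,\delta_i^\vee)$.
- $L$-factors have no zeros. Those of tempered representations have no poles in $\mathrm{Re}\,s>0$.

The Siegel–Weil section of $\phi\otimes\phi'$ restricts on $G\times1$ to $\langle\omega(g)\phi,\phi'\rangle$. So on $\mathcal C$, the integral $\mathcal Z(\alpha/2)$ is the pairing of §2.4. That nonvanishing of $\mathcal Z^*(\alpha/2)$ implies $\theta(\pi)\neq0$ is standard [GQT, §11].

Conversely, suppose $\theta(\pi)\ne0$. Write $\pi=L(m;\pi_1)$ as in Theorem A(3). Then $\Pi_1=\Theta(\pi_1)$ is irreducible, $\beta_{\pi_1}\ne0$, and $L(c,\pi_1)$ is finite. This proves the theorem if $m$ is empty.

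In general, write $\delta_i=\delta_i^0\nu^{s_i}$. For $z$ in the tube $\mathcal T=\{\mathrm{Re}\,z_i>b\}$, put
$$m_z=\delta^0_1\nu^{z_1}\times\dots\times\delta^0_r\nu^{z_r},\qquad S_z=m_z\rtimes\pi_1,$$
$$L_z(s)=L(s,\pi_1)\,L(s,m_z)\,L(s,m_z^\vee).$$
Fix Fock vectors $\phi,\phi'$. Fix $K$-finite vectors $f\in S_z$ and $f'\in S_z^\vee$, independent of $z$ in the compact picture. Let $\mathcal Z^*(s,z)$ be the corresponding zeta integral divided by $L_z(s+\frac12)$.

**Step 1: $\mathcal Z^*(s,z)$ is holomorphic on $\mathbb C\times\mathcal T$.** Locally in $z$, it is jointly holomorphic for large $\mathrm{Re}\,s$. For almost all $z$, the representation $S_z$ is irreducible with $L$-factor $L_z$, so the function is entire in $s$.

Expand in $s$ about a point with large real part, with coefficients $a_n(z)$. The plurisubharmonic functions $\frac1n\log|a_n(z)|$ are locally uniformly bounded above, and tend to $-\infty$ almost everywhere. By Fatou's lemma and the mean value inequality, they do so locally uniformly. This is Hartogs' argument, and it proves the claim.

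**Step 2: a formula on a strip.** Let $\Theta'$ be the lift from $H$ to $G$ defined by $\bar\omega$. The pairing $\beta_{\pi_1}$ gives a surjection $p:\Theta'(\Pi_1)\to\pi_1$.

For $z\in\mathcal T$, Proposition 4.2(1) applies in both directions. It gives isomorphisms
$$\kappa_z:\Theta(S_z)\to m_z\rtimes\Pi_1,\qquad\kappa_z':\Theta'(m_z\rtimes\Pi_1)\to m_z\rtimes\Theta'(\Pi_1),$$
which depend holomorphically on $z$.

On the nonempty strip $b<\mathrm{Re}\,z_i<c$, Proposition 4.2(2) gives
$$\mathcal Z(\alpha/2,z)=C\,\big\langle\kappa_z(\phi\otimes f),\ \bar\kappa_z(\phi'\otimes f')\big\rangle .$$
The map $\bar\kappa_z$ is a Godement–Jacquet integral of $\mathrm{ev}\,\phi'$ against a coefficient of $m_z^\vee$, at the point $c$. The map $\kappa_z'$ is the integral of its Fourier transform against the dual coefficient of $m_z$, at the point $1-c$. Both converge on the strip.

The Godement–Jacquet functional equation [GJ] relates them by the factor $L(c,m_z^\vee)/L(1-c,m_z)$, up to a nowhere vanishing holomorphic function. Therefore
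$$\mathcal Z^*(\alpha/2,z)=\frac{\varepsilon(z)\,\big\langle(m_z\rtimes p)\,\kappa_z'\big(\phi'\otimes\kappa_z(\phi\otimes f)\big),\ f'\big\rangle}{L(c,\pi_1)\,L(c,m_z)\,L(1-c,m_z)},\tag{7.1}$$
with $\varepsilon$ holomorphic and nowhere zero on $\mathcal T$.

**Step 3: continuation.** On $\mathcal T$ we have $\mathrm{Re}\,z_i+1-c>0$. So the denominator in (7.1) is finite and nonzero throughout $\mathcal T$. By Step 1, (7.1) holds on all of $\mathcal T$.

Take $z=(s_1,\dots,s_r)$ and $0\ne f'\in\pi^\vee\subset S_z^\vee$. Then $L_z(s)=L(s,\pi)$, and the left side of (7.1) is a normalized zeta integral of $\pi$. The maps $\kappa_z$, $\kappa_z'$ and $m_z\rtimes p$ are surjective. So the right side is nonzero for suitable $\phi,\phi',f$. ∎

Corollary D follows from Theorem C and the Rallis inner product formula, as in [GQT, §11].

## References

[A] H. Atobe, *On the non-vanishing of theta liftings of tempered representations of U(p,q)*, arXiv:1610.07794.

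[AB1] J. Adams, D. Barbasch, *Reductive dual pair correspondence for complex groups*, J. Funct. Anal. 132 (1995).

[AB2] J. Adams, D. Barbasch, *Genuine representations of the metaplectic group*, Compositio Math. 113 (1998).

[AG] H. Atobe, W. T. Gan, *Local theta correspondence of tempered representations and Langlands parameters*, Invent. Math. 210 (2017).

[BH] P. Bakić, M. Hanzer, *Theta correspondence for p-adic dual pairs of type I*, J. reine angew. Math. 774 (2021).

[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[FSX] Y. Fang, B. Sun, H. Xue, *Godement–Jacquet L-functions and full theta lifts*, arXiv:1709.05759.

[GJ] R. Godement, H. Jacquet, *Zeta functions of simple algebras*, Lecture Notes in Math. 260, 1972.

[GQT] W. T. Gan, Y. Qiu, S. Takeda, *The regularized Siegel–Weil formula (the second term identity) and the Rallis inner product formula*, Invent. Math. 198 (2014); numbering as in arXiv:1207.4709.

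[GT] W. T. Gan, S. Takeda, *A proof of the Howe duality conjecture*, J. Amer. Math. Soc. 29 (2016).

[GW] Z. Geng, K. Wu, *Multiplicity one property for archimedean theta correspondence*, arXiv:2609.26630.

[H] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989).

[He] H. He, *Theta correspondence I. Semistable range: construction and irreducibility*, Commun. Contemp. Math. 2 (2000).

[I] A. Ichino, *Theta lifting for tempered representations of real unitary groups*, arXiv:2008.06174.

[K] S. Kudla, *On the local theta-correspondence*, Invent. Math. 83 (1986).

[KaV] M. Kashiwara, M. Vergne, *On the Segal–Shale–Weil representations and harmonic polynomials*, Invent. Math. 44 (1978).

[KV] A. Knapp, D. Vogan, *Cohomological induction and unitary representations*, Princeton, 1995.

[KZ] A. Knapp, G. Zuckerman, *Classification of irreducible tempered representations of semisimple groups*, Ann. of Math. 116 (1982).

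[L1] J.-S. Li, *Singular unitary representations of classical groups*, Invent. Math. 97 (1989).

[L2] J.-S. Li, *Theta lifting for unitary representations with non-zero cohomology*, Duke Math. J. 61 (1990).

[LM] H. Y. Loke, J.-J. Ma, *Invariants and K-spectrums of local theta lifts*, Compositio Math. 151 (2015).

[LPTZ] J.-S. Li, A. Paul, E.-C. Tan, C.-B. Zhu, *The explicit duality correspondence of (Sp(p,q), O\*(2n))*, J. Funct. Anal. 200 (2003).

[LR] E. Lapid, S. Rallis, *On the local factors of representations of classical groups*, in Automorphic representations, L-functions and applications, de Gruyter, 2005.

[M] C. Mœglin, *Correspondance de Howe pour les paires réductives duales: quelques calculs dans le cas archimédien*, J. Funct. Anal. 85 (1989).

[P] A. Paul, *Howe correspondence for real unitary groups*, J. Funct. Anal. 159 (1998); *II*, Proc. Amer. Math. Soc. 128 (2000); *On the Howe correspondence for symplectic-orthogonal dual pairs*, J. Funct. Anal. 228 (2005).

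[Pr] T. Przebinda, *The duality correspondence of infinitesimal characters*, Colloq. Math. 70 (1996).

[V1] D. Vogan, *The algebraic structure of the representations of semisimple Lie groups I*, Ann. of Math. 109 (1979).

[V2] D. Vogan, *Representations of real reductive Lie groups*, Birkhäuser, 1981.

[W] N. Wallach, *Real reductive groups I, II*, Academic Press, 1988, 1992.

[Y] S. Yamana, *L-functions and theta correspondences*, Invent. Math. 196 (2014).
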